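# Localization at every disorder for non-local Schrödinger operators in one and two dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $H=T+V$ on $\ell^2(\mathbb Z^d)$, where $T$ is a real symmetric convolution operator and $V$ is an arbitrary i.i.d. potential plus independent Cauchy noise of strength $\lambda>0$. For $d=2$ and short-range $T$ we prove exponential and dynamical localization at all energies and all $\lambda$. The localization length is at most $\exp(\lambda^{-C})$ for small $\lambda$. For $d\le2$ we prove pure point spectrum at all $\lambda$ for every kernel bounded by a summable power. In every dimension we prove that transport is at most diffusive at all times. The main step is a quantitative weak-localization inequality: the conductivity drops by a definite amount whenever the length scale grows by a definite factor.

## 1. Introduction

Kondratiev, Molchanov and Vainberg [KMV] study $\mathcal L+v$, where $\mathcal L$ generates a symmetric random walk with light, moderate or heavy tails and $v$ is a local perturbation. Their first question is when the spectrum is absolutely continuous. We take up this question for the lattice version of their operator in a homogeneous random environment. In that setting it contains the two-dimensional Anderson localization problem.

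Let $a\in\ell^1(\mathbb Z^d)$ be real and even, and put
$$H=T+V,\qquad (T\psi)(x)=\sum_y a(x-y)\psi(y),\qquad V_x=W_x+\lambda\omega_x .$$
The $\omega_x$ are independent standard Cauchy variables. The $W_x$ are i.i.d., independent of $\omega$, and have **any** law. The case $W=0$ is the Lloyd model [Ll]. For $a\ge0$, $T$ is a random walk generator plus a constant. We write
$$\kappa=2+1/\lambda,\qquad G(x,y;z)=(H-z)^{-1}(x,y),\qquad |x|=|x|_\infty .$$

**Theorem 1.** Let $d\le2$ and let $a$ decay exponentially; nearest-neighbour hopping is included. There is $C=C(a)$ such that, for every $\lambda>0$ and every law of $W$, the following holds with
$$\xi=\exp(\kappa^{C}).$$
For all $E\in\mathbb R$, all bounded intervals $I$ and all $x,y$,
$$\limsup_{\eta\downarrow0}\mathbb E|G(x,y;E+i\eta)|^{1/8}\le\kappa^Ce^{-|x-y|/\xi},$$
$$\mathbb E\sup_{t\in\mathbb R}|\langle\delta_x,e^{-itH}1_I(H)\delta_y\rangle|\le\kappa^C|I|^{1/2}e^{-|x-y|/(2\xi)} .$$
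Almost surely $H$ has an orthonormal basis of eigenfunctions, each of which is $O(e^{-|x|/(4\xi)})$.

**Theorem 2.** Let $d\le 2$ and suppose that
$$\sum_x|x|^{d+2\gamma}a(x)^2<\infty\quad\text{for some }\gamma\in(0,\tfrac12].\tag{A}$$
Then for every $\lambda>0$ and every law of $W$, $H$ almost surely has pure point spectrum.

Condition (A) holds whenever $a(x)=O(|x|^{-p})$ with $p>d$. It therefore covers all three classes of tails in [KMV], including the transient walks, and all fractional Laplacians.

**Theorem 3.** In every dimension, for all $\lambda,t>0$ and every law of $W$,
$$\mathbb E\sum_x|x|_2^2\,|\langle\delta_x,e^{-itH}\delta_0\rangle|^2\le\frac{22\,t}{\lambda}\sum_x|x|_2^2\,a(x)^2 .$$

### Previous results and what is new

Aizenman and Molchanov [AM] proved localization, for power-law kernels too, at large disorder or extreme energies.

*Dimension two.* The scaling theory [AALR] predicts localization at every disorder, with a localization length exponentially large in the mean free path. The spectral statement is Problem 2 in Simon's list [Si]. The best result is a recent OpenAI preprint [O1], which proves pure point spectrum for nearest-neighbour hopping and uniformly distributed potentials. It states that it does not assert exponential decay, dynamical localization or bounds uniform in energy. To our knowledge, Theorem 1 is the first proof of these properties at all energies and arbitrarily weak disorder in two dimensions, and the first upper bound on the localization length in that regime. The bound has the predicted form, up to the power of $1/\lambda$.

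*Long-range hopping.* For $d=1$ and $a(x)=|x|^{-p}$, localization at every disorder was proved for $p>8$ by Jakšić and Molchanov [JM]. Jiang and Shi [JS] reached $p>3/2$ for uniform potentials. For our potentials, Theorem 2 gives the whole range $p>1$ and assumes no regularity of the kernel. We know of no earlier all-disorder result for long-range hopping in $d=2$.

*Transport.* At weak disorder, diffusion has been established up to times that are a power of the inverse disorder [ESY, BDH]. For $d\ge3$, absolutely continuous spectrum is proved in [O2], which leaves diffusion open. Theorem 3 gives, for our potentials, the upper bound in Simon's Problem 3.

*Limitations.* We need a Cauchy component in the potential, although it can be arbitrarily weak and, in Theorem 1, can be truncated (see the end of Section 7). The uniform law alone is not covered, so our theorems do not contain those of [O1] or [JS].

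### Method and credit

A Cauchy potential is equivalent to a scattering channel closed with a random phase. On average, such a channel acts as a voltage probe [Bü, PSFB, RK]. The resulting energy comparison, identity (2.2) below, appears in [O1]. So does the general plan of showing that the energy of affine data becomes small and then bootstrapping. The conductances we start from also appear in [Sa]. We prove everything we use from this framework.

The new argument is Proposition 5.2. It replaces the limiting argument outlined in [O1] with an inequality between two comparable scales. If the conductivity did not drop, conductances could not fluctuate. We prove that they must fluctuate, a rigorous form of the phenomenon described in [LS].

**Conventions.** Constants $c,C$ depend only on $a,d,\gamma$ unless stated otherwise. We write $X\lesssim Y$, or $X=O(Y)$, for $|X|\le\kappa^CY$. These bounds are uniform in $E$, in the law of $W$ and in all scale parameters. The Hilbert–Schmidt and trace norms are $\|\cdot\|_2$ and $\|\cdot\|_1$, and $B_L=\{|x|\le L\}$.

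## 2. Closing channels

Let $S=S^{\mathsf T}$ be unitary on $\ell^2(U)$, with $U$ countable. Put $t_{xy}=|S_{xy}|^2$ and $t(X,Y)=\sum_{x\in X,y\in Y}t_{xy}$. For real finitely supported $f,g$ define
$$\mathcal E(f,g)=\tfrac12\sum_{x,y}t_{xy}(f_x-f_y)(g_x-g_y)=\sum_xf_xg_x-\sum_{x,y}t_{xy}f_xg_y ,$$
and $\mathcal E(f)=\mathcal E(f,f)$. If $f=1$ on $X$ and $f=0$ on $Y$, then $t(X,Y)\le\mathcal E(f)$.

Let $M\subset U$ be finite. Let $Z=\operatorname{diag}(z_x)_{x\in M}$ have independent entries, uniform on the unit circle. *Closing* $M$ produces the matrix
$$S^M=S_{M^cM^c}+\Delta,\qquad \Delta=S_{M^cM}\,\Theta\, S_{MM^c},\qquad \Theta=(Z^{-1}-S_{MM})^{-1}.\tag{2.1}$$
The inverse exists almost surely, since $\det(1-S_{MM}Z)$ is a nonzero polynomial.

Equivalently, extend a vector $\psi$ from $M^c$ to $U$ by requiring $\psi_x=z_x(S\psi)_x$ on $M$. Then $S^M\psi$ is the restriction of $S\psi$ to $M^c$. So $S^M$ is a symmetric isometry, hence unitary, and the order in which sites are closed is irrelevant.

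Sites that have not been closed are *open*. We write $t^M,\mathcal E^M$ for the quantities associated with $S^M$. Closed sites are omitted from all sets and sums.

**Lemma 2.1.**

(a) For $w\in\ell^2(M)$, the vector $S_{M^cM}\Theta w$ has mean zero and $\mathbb E\|S_{M^cM}\Theta w\|^2\le\|w\|^2$. Hence, for $x,y\notin M$ and $Y\subset M^c$,
$$\mathbb E S^M_{xy}=S_{xy},\qquad \mathbb E t^M_{xy}=t_{xy}+\mathbb E|\Delta_{xy}|^2,\qquad \mathbb E\|\Delta1_Y\|_2^2\le t(M,Y).$$

(b) If $X,Y$ are disjoint and $M\subset X\cup Y$, then $\mathbb E\,t^M(X,Y)\le t(X,Y)$.

(c) If $X,Y\subset M^c$, $X$ is finite and $p>0$, then $\mathbb E\,t^M(X,Y)^p\ge t(X,Y)^p$.

(d) For fixed operators $A,B$ and $b>0$, the singular values of $A\Theta B$ satisfy
$$\mathbb E\sum_n\min(s_n(A\Theta B),b)^2\le6b\|A\|_2\|B\|_2 .$$
In particular $\mathbb P(\|A\Theta B\|_2>b)\le6\|A\|_2\|B\|_2/b$, and $\mathbb E\|A\Theta B\|_2^p\le C_p\|A\|_2^p\|B\|_2^p$ for $0<p<1$.

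(e) Let $S'$ be another symmetric unitary, closed with the same $Z$. If $I\subset M^c$ and $X=I\cup M$, then $\mathbb E\|(S^M-S'^M)_{II}\|_1\le\|(S-S')_{XX}\|_1$.

*Proof.* For (a), (c) and (d), replace $Z$ by $\zeta Z$ with $\zeta$ uniform on the circle, and condition on $Z$.

(a) Put $w_n=(S_{MM}Z)^nw$. Then $S_{M^cM}\Theta w=\sum_{n\ge0}\zeta^{n+1}S_{M^cM}Zw_n$. By unitarity, $\|S_{M^cM}Zw_n\|^2=\|w_n\|^2-\|w_{n+1}\|^2$. Apply Parseval's identity.

(b) If $M\subset X$, then (a) gives $\mathbb Et^M(X,Y)\le t(X\setminus M,Y)+t(M,Y)$. In general, close $M\cap X$ and then $M\cap Y$.

(c) The block $S^M_{XY}$ is bounded and holomorphic for $|\zeta|<1$, and equals $S_{XY}$ at $\zeta=0$. Positive powers of its Hilbert–Schmidt norm are subharmonic.

(d) Normalize $\|A\|_2=\|B\|_2=1$. Up to a factor $\zeta$, the operator $A\Theta B$ is a block of
$$F(\zeta)=P(1-\zeta S_{MM}Z)^{-1}P^*,\qquad P=\begin{pmatrix}AZ\\B^*\end{pmatrix}.$$
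Here $F$ has finite rank, $\operatorname{Re}F\ge0$ and $\operatorname{Tr}F(0)=2$. Thus $(1+F/b)^*(1+F/b)\ge1+F^*F/b^2$, and $\log|\det(1+F/b)|$ is nonnegative and harmonic in the disc. By Fatou's lemma,
$$\mathbb E\sum_n\log(1+s_n(F)^2/b^2)\le2\log\det(1+F(0)/b)\le4/b .$$
Now use $\log(1+u)\ge\min(u,1)\log2$. (The weak-type consequence is well known; compare [AENSS].)

(e) The resolvent identity gives $(S^M-S'^M)_{II}=J(S-S')_{XX}J'^{\mathsf T}$, where $J=(1_I,\ S_{IM}\Theta)$ and $J'$ is defined in the same way from $S'$. By (a), $\mathbb E\|Jw\|^2\le\|w\|^2$, and likewise for $J'$. Use the singular value decomposition of $(S-S')_{XX}$ and Cauchy–Schwarz. ∎

**Lemma 2.2 (Dirichlet principle).** The bilinear form $D_M=\mathcal E-\mathbb E\,\mathcal E^M$ satisfies $0\le D_M\le\mathcal E$. If $f=0$ on $M$, then
$$D_M(f)=\mathbb E\sum_{x,y}f_xf_y|\Delta_{xy}|^2 .$$
If $0\le f\le1$ and the sites of $M$ are closed one at a time up to a stopping time, the final energy $\mathcal E'$ satisfies $\mathbb E\,\mathcal E'(f)^2\le\mathcal E(f)^2+640\,\mathcal E(f)$.

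*Proof.* Close a single site $x$. Let $S_0$ be the block of $S$ off $x$, and put
$$u=(S_{yx})_{y\ne x},\qquad \tau=\|u\|^2=1-|S_{xx}|^2,\qquad c=\frac{z_x}{1-z_xS_{xx}} .$$
If $\tau=0$ nothing changes. Otherwise the new matrix is $S_0+c\,uu^{\mathsf T}$, where $\mathbb Ec=0$, $\mathbb E|c|^2=1/\tau$ and $|c|\le2/\tau$.

Put $g=f-f_x$, $j(f)=\sum_yg_y|u_y|^2$ and $m=\sum_yg_y^2|u_y|^2$. Expand the second formula for $\mathcal E$, using $\overline{S_0}u=-S_{xx}\bar u$ and $|1+cS_{xx}|=|c|$. The result is
$$\mathcal E^{\{x\}}(f)-\mathcal E(f)=-2\operatorname{Re}\big(c\,(gu)^{\mathsf T}\overline{S_0}\,(gu)\big)-|c|^2j(f)^2 .\tag{2.2}$$
Its mean is $-j(f)^2/\tau$. Iterating gives $D_M\ge0$. The formula for $f$ vanishing on $M$ follows from Lemma 2.1(a).

Since $j(f)^2\le\tau m$, the modulus of (2.2) is at most $4|c|m$. Also $m=j(f^2)-2f_xj(f)$. For $0\le f\le1$, the second moment of (2.2) is therefore at most $128\,(j(f)^2+j(f^2)^2)/\tau$. Hence $\mathcal E(f)^2+128(\mathcal E(f)+\mathcal E(f^2))$ is a supermartingale. Finally, $\mathcal E(f^2)\le4\mathcal E(f)$. ∎

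The next lemma says that a wave entering $M$ acquires a random back-reflection when $M$ is closed, and that a bounded test variable detects it.

**Lemma 2.3.** Let $v\in\ell^2(M^c)$ and $b>0$. Put $\alpha=v^{\mathsf T}\Delta v$, $\varphi=\|1_MSv\|^2$ and $J=t(M,M^c)$. There is a random variable $\beta=\beta(Z)$ with $|\beta|\le3b$ such that:

(i) $\mathbb E\beta=0$, and $\mathbb E[\beta\,S'^M_{xy}]=0$ for every fixed symmetric unitary $S'$ whose index set contains $M$;

(ii) $q=\mathbb E[\alpha\bar\beta]$ is nonnegative, and
$$\varphi\le(qJ)^{1/2}+q/b+C(\mathbb E|\alpha|^2)^{1/2}(1+J)^{1/2}(q/b^2)^{1/4}.$$

*Proof.* Close the sites $x_1,x_2,\dots$ of $M$ in order. Let $S^{(i)}$ be the matrix just before step $i$, and let $\tau_i,c_i$ be as above. Omit steps with $\tau_i=0$. Put
$$y_i=(S^{(i)}v)_{x_i},\qquad e_i=t^{(i)}(x_i,M^c)\le\tau_i .$$
Then $\alpha=\sum c_iy_i^2$, so $\mathbb E|\alpha|^2=\mathbb E\sum|y_i|^4/\tau_i$.

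The vector $1_{M^c}S^{(i)}v$ is a martingale whose squared norm goes from $\|v\|^2-\varphi$ to $\|v\|^2$. Summing the variances of its increments gives
$$\varphi=\mathbb E\sum_i|y_i|^2e_i/\tau_i .\tag{2.3}$$
Let $J_i=\mathcal E^{(i)}(1_M)$, so that $J_1=J$. By (2.2), $J_i$ is the conditional expectation of $\sum_{k\ge i}e_k^2/\tau_k$ given the past.

Define $\beta=\sum\vartheta_ic_iy_i^2$ as follows. Take $\vartheta_i=\min(1,b\tau_i/|y_i|^2)$ until a partial sum first exceeds $b$ in modulus, and $\vartheta_i=0$ afterwards. Each increment has modulus at most $2b$, so $|\beta|\le3b$.

The conditional expectation of $S'^M_{xy}$ given the first $i$ phases is bounded and holomorphic in $z_{x_i}$. So is $c_i$, which vanishes at $z_{x_i}=0$. This proves (i).

Next, $q=\mathbb E\sum\vartheta_i|y_i|^4/\tau_i\ge\mathbb E|\beta|^2$. The probability of stopping is therefore at most $q/b^2$. Split (2.3) into three parts.

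- Steps with $\vartheta_i=1$ contribute at most $(qJ)^{1/2}$, by Cauchy–Schwarz.
- If $0<\vartheta_i<1$, then $|y_i|^2=\vartheta_i|y_i|^4/(b\tau_i)$. These steps contribute at most $q/b$.
- Steps after stopping contribute at most $(\mathbb E|\alpha|^2)^{1/2}(\mathbb E[J_{\rm stop}1_{\rm stop}])^{1/2}$.

By Lemma 2.2 and Cauchy–Schwarz, $\mathbb E[J_{\rm stop}1_{\rm stop}]\le C(1+J)(q/b^2)^{1/2}$. This proves (ii). ∎

## 3. The scattering matrix of $H$

Fix $E\in\mathbb R$ and put
$$\mathcal G=(T+W-E-i\lambda)^{-1},\qquad S=1+2i\lambda\mathcal G .$$
This Cayley transform is symmetric and unitary. The phases $z_x=(\omega_x+i)/(\omega_x-i)$ are independent and uniform. We apply Section 2 conditionally on $W$.

For finite $M$ let
$$\mathcal G^M=(T+W+\lambda\omega1_M-E-i\lambda1_{M^c})^{-1}.$$
Woodbury's formula for the perturbation $\lambda(\omega+i)1_M$, together with $2i/(\omega+i)-1=-z^{-1}$, gives
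$$\mathcal G^M=\mathcal G+2i\lambda\,\mathcal G1_M\Theta1_M\mathcal G .\tag{3.1}$$
So $S^M=1+2i\lambda\mathcal G^M$ on $M^c$. Closing a site thus replaces the absorption $-i\lambda$ by the true potential $\lambda\omega_x$. Formula (3.1) also holds starting from any $\mathcal G^N$ and $S^N$.

**Proof of Theorem 3.** Give each site two channels, of strengths $\lambda$ and $\eta>0$. That is, define $P\delta_{(x,1)}=\sqrt\lambda\,\delta_x$ and $P\delta_{(x,2)}=\sqrt\eta\,\delta_x$, and put $\mathcal G_\eta=(T+W-E-i\lambda-i\eta)^{-1}$. Then $1+2iP^{\mathsf T}\mathcal G_\eta P$ is symmetric and unitary.

Close $M\times\{1\}$ and let $M\uparrow\mathbb Z^d$. By the computation in (3.1) and strong resolvent convergence, the block on the second channels tends strongly to $1+2i\eta(H-E-i\eta)^{-1}$. For finitely supported $f$ on $\mathbb Z^d$, Lemma 2.2 and Fatou's lemma give
$$\eta^2\,\mathbb E\|[(H-E-i\eta)^{-1},f]\|_2^2\le(\lambda+\eta)^2\,\mathbb E\|\mathcal G_\eta[T,f]\mathcal G_\eta\|_2^2\le\mathbb E\|\mathcal G_\eta[T,f]\|_2^2 .$$
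Put $F(t)^2=\mathbb E\|[e^{-itH},f]\|_2^2$. Integrating over $E$ and using Plancherel's theorem,
$$\int_0^\infty e^{-2\eta s}F(s)^2\,ds\le\frac{\|[T,f]\|_2^2}{2\eta^2\lambda}.$$
Since $F$ is subadditive, $F(t)^2\le\frac4t\int_0^tF^2$. Taking $\eta=1/(2t)$ gives $F(t)^2\le8e\,(t/\lambda)\|[T,f]\|_2^2$.

Put $N(y)=\sum_x(f_{x+y}-f_x)^2$. By stationarity, the last inequality reads
$$\sum_yN(y)\,\mathbb E|e^{-itH}(y,0)|^2\le\frac{8e\,t}{\lambda}\sum_yN(y)a(y)^2 .$$
Take $f=\phi(\cdot/n)$ with $\phi$ a smooth radial bump. Then $n^{2-d}N(y)$ tends to $c|y|_2^2$ and is bounded by $C|y|_2^2$. Fatou's lemma and dominated convergence finish the proof. ∎

From now on $d\le2$ and (A) holds. Put $\rho(L)=L^{-\gamma}$. If $a$ decays exponentially, we may instead take $\rho(L)=e^{-cL/\kappa}$.

**Lemma 3.1.** The following hold for every $W$ and $n\ge1$.

(a) Suppose $|f|\le1$, $\operatorname{Lip}f\le4/L$, and $f$ is supported in a box of side $nL$. Then $\mathcal E(f)\lesssim n^d$, and $\mathcal E(f)\lesssim nL^{-\gamma}$ if $d=1$. If $d=2$, every $f$ satisfies $\mathcal E(f)\lesssim|\operatorname{supp}f|\,(\operatorname{Lip}f)^2$.

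(b) Suppose $\operatorname{dist}(X,Y)\ge L$ and one of $X,Y$ lies in a box of side $nL$. Then $t(X,Y)\lesssim n^d\rho(L)$. If $S'$ is built from a potential $W'$ equal to $W$ off $Y$, then $\|(S-S')_{XX}\|_1\lesssim n^d\rho(L)$.

*Proof.* (a) We have $\mathcal E(f)=2\lambda^2\|\mathcal G[T,f]\mathcal G\|_2^2\le2\lambda^{-2}\|[T,f]\|_2^2$, and
$$\|[T,f]\|_2^2\le2|\operatorname{supp}f|\sum_ya(y)^2\min(2\|f\|_\infty,|y|\operatorname{Lip}f)^2 .$$
Now use (A).

(b) If $Y$ is the bounded set, enlarge $X$ to $\{\operatorname{dist}(\cdot,Y)\ge L\}$. Let $\chi'$ and $\chi$ be functions of $\operatorname{dist}(\cdot,X)$ that decrease linearly from $1$ to $0$ on $[L/4,L/2]$ and on $[3L/4,L]$ respectively. Put
$$K=1_X\mathcal G[T,\chi]=1_X\mathcal G\chi'[T,\chi]+1_X\mathcal G(1-\chi')[T,\chi].$$
Only jumps of length at least $L/4$ enter $\chi'[T,\chi]$, so $\|\chi'[T,\chi]\|_2^2\lesssim n^d\rho(L)$. As in (a), $\|[T,\chi]\|_2^2\lesssim n^d$. Moreover, by (A) and Cauchy–Schwarz,
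$$\|1_X\mathcal G(1-\chi')\|=\|1_X\mathcal G[T,\chi']\mathcal G\|\lesssim\sum_y|a(y)|\min(1,|y|/L)\lesssim L^{-\gamma/2}.$$
For exponentially decaying $a$, the Combes–Thomas estimate bounds this norm by $2\lambda^{-1}e^{-cL/\kappa}$. In both cases $\|K\|_2^2\lesssim n^d\rho(L)$.

The first claim follows from $1_XS1_Y=2i\lambda K\mathcal G1_Y$.

For the second, $\chi W=\chi W'$ implies $\chi(\mathcal G-\mathcal G')=\mathcal G[T,\chi](\mathcal G-\mathcal G')$. Thus $1_X(S-S')=K(S-S')$. Combining this with its transpose gives $(S-S')_{XX}=K(S-S')K^{\mathsf T}$, whose trace norm is at most $2\|K\|_2^2$. ∎

## 4. One insulating scale suffices

Let $I$ be finite, $O$ cofinite and $I\cap O=\varnothing$. Close all other sites, $N=(I\cup O)^c$, and put $\theta(I,O)=t^N(I,O)^{1/2}$. Define
$$\theta_L=\theta(B_L,B_{2L}^c),\qquad \Phi(L)=\mathbb E\,\theta_L^{1/8}.$$
So $\theta_L^2$ is the conductance of an annulus. By Lemmas 2.2 and 3.1(a), $\mathbb E\theta_L^2\lesssim1$.

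**Proposition 4.1.** There is $C_1$ with the following property. Suppose
$$L_0\ge\kappa^{C_1},\qquad \mathbb E\theta_{L_0}^2\le\kappa^{-C_1},\tag{4.1}$$
and put $L_k=10^kL_0$. Then $\Phi(L_k)\le10^{-k\gamma/16}$. If $a$ decays exponentially, then $\Phi(L_k)\le2^{-(3/2)^k}$.

*Proof.* We prove the recursion
$$\Phi(10L)\lesssim\Phi(L)^{3/2}+\rho(L)^{1/16}.\tag{4.2}$$
Put $X_1=\theta(B_{10L},B_{12L}^c)$ and $X_2=\theta(B_{18L},B_{20L}^c)$. As above, $\mathbb EX_i^2\lesssim1$.

*Covering.* Write $X_i=\theta(I,O)$. Partition $I$ into at most $C$ sets $I_j\subset x_j+B_L$, with $x_j\in I$. Subadditivity and Lemma 2.1(c) give $\mathbb EX_i^{1/8}\le\sum_j\mathbb E\theta(I_j,O)^{1/8}$. To estimate each term, first close $x_j+(B_{2L}\setminus B_L)$, and then apply Lemma 2.1(b) and Jensen's inequality. Each term is at most $\Phi(L)$. Interpolating between the moments of order $1/8$ and $2$,
$$\mathbb EX_i^{1/7}\lesssim\Phi(L)^{104/105}.$$

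*Decoupling.* Define $X_1'$ using the potential $W1_{B_{15L}}$ in place of $W$, and $X_2'$ using $W1_{B_{15L}^c}$. These two variables are independent. By unitarity,
$$\theta(I,O)^2=\operatorname{Tr}\big(1-(S^N_{II})^*S^N_{II}\big)=\operatorname{Tr}\big(1-(S^N_{OO})^*S^N_{OO}\big).$$
Use the first formula for $X_1$ and the second for $X_2$. Lemmas 2.1(e) and 3.1(b) give $\mathbb E|X_i^2-X_i'^2|\lesssim\rho(L)$. Therefore
$$\mathbb E(X_1X_2)^{1/7}\lesssim\Phi(L)^{208/105}+\rho(L)^{1/14}.\tag{4.3}$$

*Two barriers in series.* Now let $I=B_{10L}$, $M=B_{18L}\setminus B_{12L}$ and $O=B_{20L}^c$. Let $S'$ be obtained by closing the two annuli between these sets. By Lemmas 2.1(b) and 3.1(b), $\mathbb E\|S'_{IO}\|_2^2\lesssim\rho(L)$. Applying Lemma 2.1(b) after closing either annulus first, we can write
$$\|S'_{IM}\|_2=X_1\zeta_1,\qquad\|S'_{MO}\|_2=X_2\zeta_2,\qquad\mathbb E\zeta_i^2\le1 .$$
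Close $M$. By (2.1), Lemma 2.1(d) and Hölder's inequality,
$$\Phi(10L)\lesssim\rho(L)^{1/16}+\mathbb E(X_1X_2\zeta_1\zeta_2)^{1/8}\le\rho(L)^{1/16}+\big(\mathbb E(X_1X_2)^{1/7}\big)^{7/8}.$$
Since $\frac{208}{105}\cdot\frac78>\frac32$ and $\Phi\lesssim1$, (4.3) gives (4.2).

Let $A=\kappa^C$ be the constant in (4.2). For $C_1$ large, induction gives $\Phi(L_k)\le(4A)^{-2}10^{-k\gamma/16}$. In the exponential case it gives $\Phi(L_k)\le(2A)^{-2}2^{-(3/2)^k}$. ∎

## 5. Quantitative weak localization

**Theorem 5.1.** For every $E$, condition (4.1) holds for some $L_0\le\exp(\kappa^C)$.

For $d=1$, Lemmas 2.2 and 3.1(a) give $\mathbb E\theta_L^2\lesssim L^{-\gamma}$, which suffices. In the rest of this section $d=2$.

### The conductivity at scale $L$

Let $r$ be the reciprocal of a large integer, to be chosen below. **Implied constants do not depend on $r$.** Put $\varepsilon=r^5$. We use the scales $L=\varepsilon^{-k}$ with integer $k\ge1+7/\gamma$, and write $R=L/\varepsilon$ for the next scale.

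For $m\in\mathbb Z^2$ define an *$L$-cell* $Q$, its *core* $Q^-$ and its enlargement $Q^+$ by
$$Q=L(m+[0,1)^2),\quad Q^-=L(m+[2\varepsilon,1-2\varepsilon)^2),\quad Q^+=L(m+[-\varepsilon,1+\varepsilon)^2).$$
The conductivity at scale $L$ is $\sigma(L)=\sigma_1(L)+\sigma_2(L)$, where
$$\sigma_j(L)=\frac1{2L^2}\sum_{x\in Q,\ y\in Q^+}\mathbb E\,t^{Q^-}_{xy}\,(x_j-y_j)^2 .$$
Apply Lemmas 2.2 and 3.1(a) to a cutoff of an affine function of slope $1/L$. This gives $\sigma(L)\lesssim1$. The same bound holds for the corresponding sum with nothing closed.

By Lemma 3.1(b) and the choice of scales,
$$t(X,Y)\lesssim\varepsilon^{-4}(\varepsilon L)^{-\gamma}\le\varepsilon^3\quad\text{if }X\subset B_{10R}\text{ and }\operatorname{dist}(X,Y)\ge\varepsilon L.\tag{5.1}$$

Let $K$ be a finite union of cores of $L$-cells, and let $Q\subset B_{5R}$ be an $L$-cell. We claim that
$$\sum_{x\in Q}\sum_y\Big|\mathbb Et^K_{xy}-1_{Q^+}(y)\,\mathbb Et^{K\cap Q}_{xy}\Big|\lesssim\varepsilon^3 .\tag{5.2}$$
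For $y\notin Q^+$, apply Lemma 2.1(b) to the sets $Q$ and $(Q^+)^c$. For $y\in Q^+$, Lemma 2.1(a,b) bounds the sum by
$$\mathbb Et^{K\cap Q}(K\setminus Q,Q^+)\le\mathbb Et(K\setminus Q,Q^+).$$
In both cases (5.1) applies.

**Proposition 5.2.** Put $\sigma_*=\kappa^{-C_1}/32$. There is $C_2$ such that, for $r\le\kappa^{-C_2}$,
$$\sigma(L)\ge\sigma_*\quad\Longrightarrow\quad\sigma(L/\varepsilon)\le\sigma(L)-\varepsilon .$$

*Proof.* Suppose that $\sigma(L)\ge\sigma_*$ and $\sigma(R)>\sigma(L)-\varepsilon$. After exchanging the axes if necessary, $\sigma_1(L)\gtrsim1$.

Let $Q_R=[0,R)^2$. In this proof we use the coordinates $\bar x=10x/R-(5,5)$. Then $Q_R=[-5,5)^2$, and $L$-cells have side $10\varepsilon$. The bound in Lemma 3.1(a) is invariant under this rescaling: it bounds $\mathcal E(h)$ by the area of the support of $h$ times $(\operatorname{Lip}h)^2$. This is where $d=2$ is used. All test functions below are supported in $[-7,7]^2$.

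Let $K$ be the union of the cores of the $L$-cells contained in $Q_R^-$. Write $D^N_M$ for the form $D_M$ associated with $S^N$.

**Step 1. Affine data lose almost no energy.** Let $\ell_j$ be a $C$-Lipschitz function equal to $\bar x_j$ on $[-6,6]^2$. We claim that
$$0\le\mathbb E\mathcal E^K(\ell_j)-\mathbb E\mathcal E^{Q_R^-}(\ell_j)\le100\big(\sigma_j(L)-\sigma_j(R)\big)+O(\varepsilon).$$
The lower bound is Lemma 2.2. For the upper bound, split both energies according to the first index $x$.

- The terms with $x\notin Q_R$ differ from their values with nothing closed by $O(\varepsilon^3)$, by Lemma 2.1(a) and (5.1).
- In the second energy, the terms with $x\in Q_R$ give $100\sigma_j(R)+O(\varepsilon^3)$.
- In the first energy, (5.2) shows that each $L$-cell in $Q_R^-$ gives $100\varepsilon^2\sigma_j(L)+O(\varepsilon^3)$. There are at most $\varepsilon^{-2}$ such cells. Each of the remaining $O(1/\varepsilon)$ cells gives $O(\varepsilon^2)$.

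This proves the claim. Add the inequalities for $j=1,2$ and put $\ell=\ell_1$. By our assumption and the monotonicity of expected energy,
$$\mathbb E\,D^N_M(\ell)\lesssim\varepsilon\qquad\text{whenever }K\subset N\subset N\cup M\subset Q_R^- .\tag{5.3}$$
If $h$ is supported in $Q_R^-$, then $\mathcal E^N(\ell,h)=D^N_{Q_R^-\setminus N}(\ell,h)$. So Cauchy–Schwarz gives
$$\mathbb E|\mathcal E^N(\ell,h)|\lesssim(\varepsilon\,\mathbb E\mathcal E(h))^{1/2}\qquad(K\subset N\subset Q_R^-).\tag{5.4}$$
We also record a consequence of (5.2), summed over cells, and Lemma 2.1(b):
$$\mathbb Et^N(X,Y)\lesssim\varepsilon\quad\text{if }X\subset Q_R,\ \operatorname{dist}(X,Y)\ge r,\ K\subset N\subset K\cup X\cup Y.\tag{5.5}$$

**Step 2. A local energy barely fluctuates.** Let $f\ge0$ be $C$-Lipschitz, supported in $[-3,3]^2$, and equal to $\max(\bar x_1,0)$ on $[-2,2]^2$. Put
$$\Lambda=[r,1]\times[-1,1],\qquad Y=([0,2]\times[-2,2])^c .$$
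Then $g=f-\ell$ is bounded and supported in $Y$, and $\operatorname{dist}(\Lambda,Y)\ge r$.

Let $K\subset N\subset K\cup\Lambda$ and $M\subset\Lambda\setminus N$. By Lemmas 2.2 and 2.1(a), $D^N_M(g)\le Ct^N(M,Y)$. With (5.3) and (5.5), this gives
$$\mathbb ED^N_M(f)\lesssim\varepsilon .\tag{5.6}$$

Extend $S^N$ and $S^K$ by zero on closed sites. Lemma 2.1(a) and (5.5) give $\mathbb E\|(S^N-S^K)1_Y\|_2^2\lesssim\varepsilon$. Only pairs meeting $Y$ contribute to $\mathcal E(f,g)$, so
$$|\mathcal E^N(f,g)-\mathcal E^K(f,g)|\le C\|(S^N-S^K)1_Y\|_2\big(\mathcal E^N(f)^{1/2}+\mathcal E^K(f)^{1/2}\big).$$
Now write $\mathcal E(f)=\mathcal E(\ell,f)+\mathcal E(f,g)$ and use (5.4). We obtain
$$\mathbb E|\mathcal E^N(f)-\mathcal E^K(f)|\lesssim\varepsilon^{1/2}.\tag{5.7}$$
The remaining steps show that (5.7) is impossible.

**Step 3. Small islands act almost additively.** Let $n=\lfloor1/(3r)\rfloor$ and define the *islands*
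$$M_j=[2r,3r]\times[3jr-\tfrac12,\ (3j+1)r-\tfrac12],\qquad0\le j<n .$$
From now on $M$ denotes their union. Close $K\cup(\Lambda\setminus M)$, and denote the resulting objects by $\hat S,\hat t,\hat{\mathcal E},\hat D$.

Let $\chi_j=\max(0,1-2\operatorname{dist}(\cdot,M_j)/r)$. On the open sites, $\chi_j=1_{M_j}$. Hence $J_j=\hat t(M_j,M_j^c)$ equals $\hat{\mathcal E}(\chi_j)$, and Lemmas 2.2 and 3.1(a) give
$$\mathbb EJ_j^2\lesssim1 .\tag{5.8}$$

For matrices put $\langle A,B\rangle_f=\sum_{x,y}f_xf_yA_{xy}\overline{B_{xy}}$, with seminorm $\|\cdot\|_f$. For a nonempty set $I$ of indices, let $M_I=\bigcup_{j\in I}M_j$. Let $\Delta^I$ be the increment (2.1) produced by closing $M_I$ in $\hat S$, extended by zero. By Lemma 2.2 and (5.6),
$$\mathbb E\|\Delta^I\|_f^2=\mathbb E\hat D_{M_I}(f-f1_{M_I})\le2\,\mathbb E\hat D_{M_I}(f)+2\,\mathbb E\mathcal E\Big(f\sum_{j\in I}\chi_j\Big)\lesssim|I|r^2 .\tag{5.9}$$
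Here we used that $f\le4r$ on the support of $\chi_j$, so that $f\chi_j$ is $C$-Lipschitz.

Write $\Delta_j=\Delta^{\{j\}}$. For $j\ne k$, put $\Delta_{jk}=\Delta^{\{j,k\}}-\Delta_j-\Delta_k$ on entries with $x,y\notin M_j\cup M_k$, and $\Delta_{jk}=0$ elsewhere.

Fix $x,y\notin M_I$. By Lemma 2.1(a), conditioning $\Delta^I_{xy}$ on $\hat S$ and on the phases in $M_{I'}$, where $I'\subset I$, gives $\Delta^{I'}_{xy}$. So the $(\Delta_{jk})_{xy}$ are the second-order terms of the orthogonal (Hoeffding) decomposition of $\Delta^I_{xy}$, and
$$\sum_{\{j,k\}\subset I}\mathbb E|(\Delta_{jk})_{xy}|^2\le\mathbb E|\Delta^I_{xy}|^2 .$$
Choose $I$ uniformly among all subsets. Given $j,k$ and $x,y\notin M_j\cup M_k$, the event $\{j,k\in I;\ x,y\notin M_I\}$ has probability at least $1/16$. Thus (5.9) gives
$$\sum_{j\ne k}\mathbb E\|\Delta_{jk}\|_f^2\lesssim r .\tag{5.10}$$

**Step 4. A single distant wave reaches the islands.** Let $F=\{x\notin\Lambda\cup Y:\bar x_1>2r\}$. This set is at distance at least $1/2$ from $M$. Put $A=\hat S_{MF}f^{1/2}$. We show that its operator norm satisfies
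$$\mathbb E\|A\|^2\gtrsim1 .\tag{5.11}$$

We first bound the Hilbert–Schmidt norm from below. Let $h=r^{-1}(\bar x_1-2r)\sum_j\chi_j$. Then $0\le h\le1$ on $M$, $h=0$ on the other open sites, and $\mathcal E(h)\lesssim r^{-2}$. We have
$$\hat{\mathcal E}(\ell,h)=\frac1{2r}\sum_{x,y\in M}\hat t_{xy}(\ell_x-\ell_y)^2-\sum_{x\in M,\ y\notin\Lambda}\hat t_{xy}h_x(\ell_y-\ell_x).$$
We estimate the three expressions in this identity.

- By (5.4), the expectation of the left side is $O(\varepsilon^{1/2}/r)=O(r^{3/2})$.
- The cells with $Q^+\subset M$ have total area at least $r/8$. For $x,y$ in such a $Q^+$, Lemma 2.1(a) gives $\mathbb E\hat t_{xy}\ge\mathbb Et^{Q^-}_{xy}$. So the first term on the right has expectation at least $\sigma_1(L)/8$.
- The last sum is at most $\|A\|_2^2+C\hat t(M,Y)$, and $\mathbb E\hat t(M,Y)\lesssim\varepsilon$.

Hence $\mathbb E\|A\|_2^2\gtrsim1$ if $C_2$ is large. Also $\mathbb E\|A\|_2^4\lesssim1$, by Lemma 2.2 applied to a $C$-Lipschitz function separating $M$ from $F$.

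It remains to exclude that this norm comes from many tiny singular values. Let
$$\Pi=\{x\in\Lambda:\tfrac16\le\operatorname{dist}(x,M)\le\tfrac13\},$$
and close $\Pi$ last when forming $\hat S$. If $S'$ is the matrix just before that step, then
$$A=A'+A'',\qquad A'=S'_{MF}f^{1/2},\qquad A''=S'_{M\Pi}\,\Theta\,S'_{\Pi F}f^{1/2}.$$
Apply (5.5) to the sets $\{\operatorname{dist}(\cdot,M)<1/6\}$ and $\{\operatorname{dist}(\cdot,M)>1/3\}$. This gives $\mathbb E\|A'\|_2^2\lesssim\varepsilon$. The set $\Pi$ is at distance at least $1/6$ from both $M$ and $F$, so the Dirichlet principle gives $\mathbb E\|S'_{M\Pi}\|_2^2+\mathbb E\|S'_{\Pi F}\|_2^2\lesssim1$.

Use Lemma 2.1(d) on the event $\|A''\|\le b$, and Cauchy–Schwarz on its complement:
$$1\lesssim\mathbb E\|A\|_2^2\lesssim\varepsilon+b+\mathbb P(\|A''\|>b)^{1/2}.$$
For a suitable $b=\kappa^{-C}$ we get $\mathbb P(\|A''\|>b)\gtrsim1$, while $\mathbb P(\|A'\|>b/2)\lesssim\varepsilon$. This proves (5.11).

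**Step 5. Reflections from different islands interfere.** Choose measurably a unit vector $v_0\in\ell^2(F)$ with $\|Av_0\|=\|A\|$, and put $v=f^{1/2}v_0$. Then $|v^{\mathsf T}Bv|\le\|B\|_f$ for every matrix $B$.

Let $\mathbb E'$ denote expectation over the phases of the open sites of $M$. Apply Lemma 2.3 to $\hat S$, $M_j$ and $v$, with $b=r$. This produces $\varphi_j,\alpha_j,\beta_j,q_j$, where $\beta_j$ depends only on $\hat S$ and the phases in $M_j$. We have $\sum_j\varphi_j=\|A\|^2$, and $\mathbb E|\alpha_j|^2\lesssim r^2$ by (5.9).

Average Lemma 2.3(ii) over $j$ and $\hat S$, and put $p=r^{-2}n^{-1}\sum_j\mathbb Eq_j$. By Hölder's inequality, (5.8) and (5.11),
$$r\lesssim r\,(p^{1/2}+p+p^{1/4}).$$
So $p\gtrsim1$, that is, $\mathbb E\sum_jq_j\gtrsim r$. Put $\Gamma_j=\mathbb E'[\Delta_j\bar\beta_j]$. Since $v^{\mathsf T}\Gamma_jv=q_j$,
$$\mathbb E\Big\|\sum_j\Gamma_j\Big\|_f^2\gtrsim r^2 .\tag{5.12}$$

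We now show that the $\Gamma_j$ are too nearly orthogonal for (5.12) to hold. For $j\ne k$, let $\mathcal E_{jk}$ be the energy of $f$ after closing $M_j\cup M_k$ in $\hat S$. With all indices restricted to the remaining open sites,
$$\mathcal E_{jk}=\sum_xf_x^2-\|\hat S\|_f^2-2\operatorname{Re}\langle\Delta^{\{j,k\}},\hat S\rangle_f-\|\Delta_j+\Delta_k+\Delta_{jk}\|_f^2 .$$
Subtract $\mathcal E^K(f)$, multiply by $\bar\beta_j\beta_k$, and apply $\mathbb E'$. By Lemma 2.3(i), the following terms disappear:

- every term that is independent of the phases in $M_j$, or of those in $M_k$;
- $\langle\Delta^{\{j,k\}},\hat S\rangle_f$ and $\langle\Delta_k,\Delta_j\rangle_f$, on integrating over $M_k$ first;
- $\langle\hat S,\Delta^{\{j,k\}}\rangle_f$, on integrating over $M_j$ first.

The term $\langle\Delta_j,\Delta_k\rangle_f$ gives $\langle\Gamma_j,\Gamma_k\rangle_f$. All other terms contain $\Delta_{jk}$. Since $|\beta_j\beta_k|\le9r^2$,
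$$|\langle\Gamma_j,\Gamma_k\rangle_f|\le9r^2\,\mathbb E'\Big[|\mathcal E_{jk}-\mathcal E^K(f)|+2(\|\Delta_j\|_f+\|\Delta_k\|_f)\|\Delta_{jk}\|_f+\|\Delta_{jk}\|_f^2\Big].$$
Sum over the at most $r^{-2}$ pairs and use (5.7), (5.9), (5.10) and Cauchy–Schwarz:
$$\sum_{j\ne k}\mathbb E|\langle\Gamma_j,\Gamma_k\rangle_f|\lesssim\varepsilon^{1/2}+r^2(r^{1/2}+r)\lesssim r^{5/2}.$$
The diagonal terms satisfy $\sum_j\mathbb E\|\Gamma_j\|_f^2\le9r^2\sum_j\mathbb E\|\Delta_j\|_f^2\lesssim r^3$.

Comparison with (5.12) gives $r^2\lesssim r^{5/2}$. This is false when $r\le\kappa^{-C_2}$ and $C_2$ is large. ∎

**Proof of Theorem 5.1.** Let $\phi(x)$ be $2-|x|/R$ truncated to $[0,1]$. Let $K$ be the union of the cores of the $L$-cells contained in $B_{2R}\setminus B_R$. By Lemma 2.2, $\mathbb E\theta_R^2\le\mathbb E\mathcal E^K(\phi)$.

Apply (5.2) to the cells in $[-3R,3R)^2$. The errors sum to $O(\varepsilon)$. The terms with $x$ outside this square contribute $O(\varepsilon^3)$, by Lemma 2.1(b) and (5.1). There are three kinds of cell.

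- If $\phi$ is constant on $Q^+$, the main term is zero.
- If $Q^+$ lies in one of the four sloping faces of $\phi$, the main term is at most $\varepsilon^2\sigma(L)$. There are at most $16\varepsilon^{-2}$ such cells.
- Each of the other $O(1/\varepsilon)$ cells gives $O(\varepsilon^2)$.

Therefore
$$\mathbb E\theta_R^2\le16\sigma(L)+O(\varepsilon).$$
Fix $r=1/\lceil\kappa^C\rceil$, with $C$ so large that Proposition 5.2 applies, the last error is at most $\kappa^{-C_1}/2$, and $1/\varepsilon\ge\kappa^{C_1}$.

At the first scale, $\sigma\lesssim1$. It then drops by at least $\varepsilon$ at each scale until it is below $\sigma_*$. This takes $O(1/\varepsilon)$ scales. Hence $\sigma(L)<\sigma_*$ for some $L\le\exp(\kappa^C)$, and $L_0=L/\varepsilon$ satisfies (4.1). ∎

## 6. Proof of Theorem 2

We use the Simon–Wolff criterion [SW]: if $\sup_{\eta>0}\|(H-E-i\eta)^{-1}\delta_0\|<\infty$ for Lebesgue-almost every $E$, then the spectral measure of $\delta_0$ for $H+v1_{\{0\}}$ is pure point for almost every $v$.

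The conditional law of $V_0$ is absolutely continuous. By Fubini's theorem and translation invariance, it therefore suffices to show that, for each fixed $E$, almost surely $\delta_0\in\operatorname{Ran}(H-E)$. Constants in this section may depend on $\lambda$ and $L_0$.

Put $\psi^N=2i\lambda\mathcal G^N\delta_0$. By (3.1), closing a further set $M$ gives
$$\psi^{N\cup M}=\begin{cases}\psi^N+S^N_{\cdot M}\Theta\,\psi^N|_M&\text{on the open sites},\\ (Z^{-1}-1)\Theta\,\psi^N|_M&\text{on }M.\end{cases}\tag{6.1}$$
Take $L_k$ from Theorem 5.1 and Proposition 4.1. Let $\Lambda_k=B_{2L_k}$, $\Lambda_{-1}=\varnothing$ and $Y_k=B_{L_{k+1}}^c$. Put
$$\psi_k=\psi^{\Lambda_k},\qquad v_k=\|1_{\Lambda_k^c}\psi_k\|,\qquad v_k'=\|1_{Y_k}\psi_k\|\le v_k .$$
Note that $v_{-1}\le2$.

Write $A_k\prec A_k'$ if, for every $\nu>0$, almost surely $A_k\le L_k^\nu A_k'$ for all large $k$. By Borel–Cantelli, a conditional moment bound or weak-type bound implies the corresponding $\prec$ bound. This remains true simultaneously for $k+1$ such bounds at level $k$. In particular, Proposition 4.1 gives $\theta_{L_k}\prec L_k^{-\gamma/2}$.

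Stationarity and Lemma 3.1(b) give $\mathbb Et(0,B_L^c)\le CL^{-d-\gamma}$. For $0\le j\le k$, Lemma 2.1(b) then yields
$$\mathbb Et^{\Lambda_{j-1}}(\Lambda_j,Y_k)\le CL_j^dL_k^{-d-\gamma}.$$
Close the shells $\Lambda_j\setminus\Lambda_{j-1}$ in order. By (6.1) and Lemma 2.1(d),
$$v_k'\prec L_k^{-(d+\gamma)/2}\Big(1+\sum_{j=0}^kL_j^{d/2}v_{j-1}\Big).$$

To pass from $\Lambda_k$ to $\Lambda_{k+1}$, first close $N=\Lambda_{k+1}\cap Y_k$. By Lemma 2.1(a), this changes $\psi$ on the open sites by a vector of norm $\prec v_k'$. The set still to be closed is $M=B_{L_{k+1}}\setminus\Lambda_k$. By Lemma 2.1(b), applied conditionally on $W$ and the phases in $N$, we have $t^{\Lambda_k\cup N}(M,\Lambda_{k+1}^c)\prec\theta_{L_{k+1}}^2$. Closing $M$ and using Lemma 2.1(d), we get
$$v_{k+1}\prec v_k'+\theta_{L_{k+1}}v_k .$$

Thus $w_k=L_k^{d/2}v_k$ satisfies $w_{k+1}\prec L_k^{-\gamma/2}(1+w_0+\dots+w_k)$. It follows that $\sum_k w_k<\infty$ almost surely, and then that $w_k\prec L_k^{-\gamma/2}$.

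For $n\ge k$, apply the second line of (6.1) with $N=\Lambda_{k-1}$ and $M=\Lambda_n\setminus\Lambda_{k-1}$. Lemma 2.1(d) gives
$$\mathbb P\big(\|1_{\Lambda_k\setminus\Lambda_{k-1}}\psi_n\|>bL_k^{d/2+\gamma/4}v_{k-1}\big)\le Cb^{-1}L_k^{-\gamma/4}.$$
So, for each $n$, with probability at least $1-C/b$,
$$\|\psi_n\|\le\sup_kv_k+b\sum_kL_k^{d/2+\gamma/4}v_{k-1}.$$
The right side is almost surely finite and does not depend on $n$. Hence $\liminf_n\|\psi_n\|<\infty$ almost surely.

A weak limit $\psi\in\ell^2$ of a subsequence satisfies $(T+V-E)\psi=2i\lambda\delta_0$ at every site. Since $T$ is bounded, $\psi$ lies in the domain of $H$. ∎

## 7. Proof of Theorem 1

We pass from fast decay to exponential decay by the finite-volume method of [ASFH], keeping track of constants. Put $s=1/8$. Let $G$ be the resolvent of $H$ at $E+i\eta$, and $G_X$ that of its restriction to $X$. For finite $X$ we allow $\eta=0$.

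*Decoupling.* Let $\mathbb E_{uv}$ denote expectation over $\omega_u,\omega_v$. We use the standard a priori bound $\mathbb E_{uv}|G_X(u,v)|^{1/2}\le C\lambda^{-1/2}$ [AM, ASFH].

Let $P(z_u,z_v)$ be a polynomial, affine in each variable, whose largest coefficient has modulus $1$. Then $|P|\le4$ on the torus. Also $\mathbb E_{uv}|P|^{-1/2}\le C$, by two applications of $\mathbb E|\alpha+\beta z|^{-1/2}\le C\max(|\alpha|,|\beta|)^{-1/2}$. So every ratio $F$ of polynomials affine in each variable satisfies
$$(\mathbb E_{uv}|F|^{2s})^{1/2}\le C\,\mathbb E_{uv}|F|^s,\qquad\text{and hence}\qquad\mathbb E_{uv}|F\,G_X(u,v)|^s\lesssim\mathbb E_{uv}|F|^s .\tag{7.1}$$
Resolvent entries are such ratios. So is the product of an entry of $G_X$ and an entry of $G_{X^c}$.

*Smallness in one box.* Keep the notation of Section 6. Close $\Lambda_k\setminus B_{L_k}$ first. At that stage the origin is open, so $\psi$ has norm at most $\theta_{L_k}$ on $\Lambda_k^c$ and at most $2$ on $B_{L_k}$. Now close $B_{L_k}$. By (6.1) and Lemma 2.1(d), $\mathbb Ev_k^s\le C\Phi(L_k)$. The same two results give $\mathbb E|\psi_k(u)|^s\le C\Phi(L_{k-1})$ for $u\in\Lambda_k\setminus\Lambda_{k-1}$.

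Put $B=\Lambda_k$ and $l=2L_k$. At $\eta=0$ the resolvent identity reads
$$G_B(0,u)=\mathcal G^B(0,u)+\sum_{v\notin B,\ u'\in B}\mathcal G^B(0,v)\,a(v-u')\,G_B(u',u).$$
By (7.1) and Proposition 4.1,
$$\mathbb E|G_B(0,u)|^s\lesssim l^d\,2^{-(3/2)^{k-1}}\qquad(u\in B,\ |u|>l/10).\tag{7.2}$$
By uniform integrability, (7.2) also holds for all sufficiently small $\eta>0$.

*Iteration.* Let $G_0=G_B\oplus G_{B^c}$, and let $T'$ be the part of $T$ that connects $B$ with $B^c$. Then
$$G=G_0-G_0T'G_0+G_0T'GT'G_0,\qquad G_0=G+G_0T'G .$$
For $v\notin B$ put
$$\alpha(v)=\sum_{u\in B}|a(u-v)|^s,\qquad\beta(v)=\sum_{u\in B}\mathbb E|G_B(0,u)|^s|a(u-v)|^s .$$
Use (7.1) and the independence of $G_B$ and $G_{B^c}$. For $y\notin B$, the two identities give
$$\mathbb E|G(0,y)|^s\lesssim\sum_{v\notin B}\big(\beta(v)+\|\beta\|_{\ell^1}\alpha(v)\big)\,\mathbb E|G_{B^c}(v,y)|^s,$$
$$\mathbb E|G_{B^c}(v,y)|^s\lesssim\mathbb E|G(v,y)|^s+\sum_{u\in B}\mathbb E|G(u,y)|^s .$$
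Put $\tau(y)=\mathbb E|G(0,y)|^s$, so that $\tau\lesssim1$. By stationarity, $\tau(y)\le\sum_wp(w)\tau(y-w)$ for $|y|>l$, with a kernel $p\ge0$. By (7.2) and the decay of $a$,
$$\sum_wp(w)e^{|w|/l}\lesssim l^{4d}\big(2^{-(3/2)^{k-1}}+e^{-cl}\big).$$
This sum is at most $1/2$ for some $k\le C\log\kappa$, because $L_0\le\exp(\kappa^C)$. For that $k$ we have $l\le\exp(\kappa^C)$.

The numbers $m_n=\sup_y\tau(y)\min(e^{|y|/l},n)$ are finite and satisfy $m_n\le\max(e\sup\tau,\ m_n/2)$. Letting $n\to\infty$ gives $\tau(y)\lesssim e^{-|y|/l}$. This is the first assertion of Theorem 1.

*Dynamics.* We use the rank-one argument of [A]. By Theorem 2 the spectrum is pure point. Let $P_E$ be the eigenprojections and $\mu_x$ the spectral measure of $\delta_x$. The function
$$h(E)=\liminf_{\eta\downarrow0}\left|\frac{G(y,x;E+i\eta)}{G(x,x;E+i\eta)}\right|$$
does not depend on $\omega_x$. At the atoms of $\mu_x$ it equals $|P_E(y,x)|/P_E(x,x)$. In particular $\int h^2d\mu_x\le1$, and Hölder's inequality gives
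$$\mathcal Q(x,y):=\sum_{E\in I}|P_E(x,y)|=\int_Ih\,d\mu_x\le\Big(\int_Ih^s\,d\mu_x\Big)^{1/2}.$$

The average $G^\circ$ of $G$ over $\omega_x$ is the resolvent with $\lambda\omega_x$ replaced by $-i\lambda$. It satisfies $|G^\circ(x,x)|\le1/\lambda$ and has the same ratio $h$. The average of $\mu_x$ over $\omega_x$ has density $\pi^{-1}\operatorname{Im}G^\circ(x,x;E+i0)$. Also $|G^\circ(y,x)|^s\le\mathbb E_{\omega_x}|G(y,x)|^s$, by subharmonicity. Fatou's lemma therefore gives
$$\mathbb E\int_Ih^sd\mu_x\le\lambda^{s-1}\int_I\liminf_{\eta\downarrow0}\mathbb E|G(y,x;E+i\eta)|^s\,dE\lesssim|I|\,e^{-|x-y|/\xi}.$$
Since $\mathcal Q(x,y)$ dominates $|\langle\delta_x,e^{-itH}1_I(H)\delta_y\rangle|$ for every $t$, the second assertion follows.

Consequently, almost surely $\sum_ye^{|x-y|/(4\xi)}\mathcal Q(x,y)<\infty$ for all $x$ and all bounded $I$. So every vector $P_E\delta_x$ has the stated decay. These vectors span the eigenspaces, and Gram–Schmidt gives the required basis. ∎

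**Remark (bounded potentials).** Theorem 1 persists if the density of $\omega_x$ is only assumed to be at most $1+\exp(-\kappa^{C})$ times the Cauchy density, with $C$ large. This includes a Cauchy law truncated at a sufficiently high level.

Indeed, (7.2) involves only the variables in $B$, so its left side at most doubles. The proof of (7.1) uses only upper bounds on the density. The Green function bound follows as before, and it gives pure point spectrum by the Simon–Wolff criterion. In the last step, the true average over $\omega_x$ is at most twice the Cauchy average, and the proof of (7.1) shows that the two averages of $|G(y,x)|^s$ are comparable.
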